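\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathfrak C}
\newcommand{\EE}{\mathcal E}
\newcommand{\Ner}{\mathcal N}
\DeclareMathOperator{\gp}{gp}

\title{On Quasi-isometries of Groups of PL-homeomorphisms\\ and of their Relatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Thompson's group $F$ and the groups of PL-homeomorphisms modelled on it are algebraically rigid: their isomorphisms are induced by homeomorphisms. We show that their large-scale geometry is not rigid.

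The torsion-free group $F$ is quasi-isometric to the wreath product $K\wr F$, formed over the dyadic rationals, for every finite group $K$. Its quasi-isometry class therefore contains infinitely many commensurability classes. All Higman--Thompson groups absorb finite groups in this way. Next, the quasi-isometry type of the group of $n$-adic PL-homeomorphisms of a circle does not depend on the length of the circle, although its isomorphism type does. Finally, Thompson's group $V$ is quasi-isometric to Neretin's group, a locally compact group that has no lattices. The proofs use the non-amenability of $F$ to alter the number of ways in which adjacent pieces of a subdivision can be joined.
\end{abstract}

\section{Background}

\subsection{The groups}\label{ssec:groups}

Bieri and Strebel \cite{BS16} attach to an interval $I$, a group of slopes $P$ and a module of breaks $A$ a group $G(I;A,P)$ of PL-homeomorphisms. There is an analogous group $T(\R/r\Z;A,P)$ for a circle. We shall be concerned with the parameters $P=\gp(n)$ and $A=\Z[1/n]$, where $n\ge2$ is an integer. For an integer $r\ge1$ put
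\[
F_{n,r}=G([0,r];\Z[1/n],\gp(n)),\qquad T_{n,r}=T(\R/r\Z;\Z[1/n],\gp(n)).
\]

It is convenient to let these groups act on a Cantor set. Order $\CC=\{0,\dots,n-1\}^\N$ and $\CC_r=\{1,\dots,r\}\times\CC$ lexicographically. The \emph{cone} $u\CC$ consists of the sequences with prefix $u$. The Higman--Thompson group $V_{n,r}$ is made up of the homeomorphisms of $\CC_r$ that have the form $u\xi\mapsto v\xi$ on each cone of some finite partition. Its subgroups preserving the linear order and the cyclic order are $F_{n,r}$ and $T_{n,r}$. All three groups are finitely presented \cite{Bro87}. For $(n,r)=(2,1)$ they are Thompson's groups $F$, $T$ and $V$.

Two kinds of larger groups will occur. Let $D\subset\CC_r$ be the set of sequences that end in zeros; it corresponds to $\Z[1/n]\cap[0,r[\,$. If $G$ is one of the three groups and $K$ is a finite group, we write
\[
K\wr G=\Big(\bigoplus\nolimits_D K\Big)\rtimes G .
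\]
This group is finitely generated, since $G$ has finitely many orbits in $D$ \cite[section 5.1]{BS16}.

Secondly, let $W$ be the compact group of all automorphisms of the rooted $n$-ary tree with boundary $\CC$. By allowing pieces of the form $u\xi\mapsto v\,w(\xi)$ with $w\in W$, one obtains \emph{Neretin's group} $\Ner_{n,r}$. It is locally compact and compactly generated, and it contains $W^r$ as an open subgroup \cite{CDM11}.

\subsection{Isomorphisms and quasi-isometries}

Isomorphisms among the groups $G(I;A,P)$ are induced by homeomorphisms \cite[Section 16]{BS16}, and so their algebraic structure remembers a good deal about their actions. For the circle groups it can even detect the length of the circle: Liousse \cite[Corollary 2]{Lio08} proves that $T_{n,r}$ is not isomorphic to $T_{n,n-1}$ if $1\le r\le n-2$. She also asks for the classification of the circle groups up to quasi-isometry, a question recorded in the Notes of \cite{BS16}.

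Much less is known about quasi-isometries. Burillo, Cleary and Stein \cite{BCS01} construct quasi-isometric embeddings among the groups $F_{n,1}$. We know of no earlier example of a group that is quasi-isometric to $F$ without being commensurable to it up to finite kernels. Nor do we know of an earlier result deciding whether Neretin's group is quasi-isometric to a finitely generated group. The usual source of such a quasi-isometry is missing, for $\Ner_{n,2}$ contains no lattice \cite{BCGM12}.

\section{Outline of the paper}

\subsection{The results}

\begin{mainthm}\label{thm:A}
Let $G$ be one of the groups $F_{n,r}$, $T_{n,r}$ or $V_{n,r}$. Then $G$ is quasi-isometric to $K\wr G$ for every finite group $K$.
\end{mainthm}

\begin{corollary}
Thompson's group $F$ is not quasi-isometrically rigid. The groups $F$ and $(\Z/p\Z)\wr F$, with $p$ ranging over the primes, are all quasi-isometric, and no two of them are commensurable up to finite kernels.
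\end{corollary}

Indeed, let $H$ be the quotient of a finite index subgroup of $(\Z/p\Z)\wr F$ by a finite normal subgroup. Then $H$ has non-trivial torsion, and all of it is $p$-torsion, whereas $F$ is torsion-free.

The second result settles the dependence on $r$ in Liousse's question for cyclic slope groups.

\begin{mainthm}\label{thm:B}
For all $r,s\ge1$ the group $T_{n,r}$ is quasi-isometric to $T_{n,s}$, and $V_{n,r}$ is quasi-isometric to $V_{n,s}$.
\end{mainthm}

\begin{mainthm}\label{thm:C}
For all $r,s\ge1$ the group $V_{n,r}$ is quasi-isometric to Neretin's group $\Ner_{n,s}$.
\end{mainthm}

We do not decide whether different values of $n$ give different quasi-isometry types, and non-cyclic slope groups are not treated.

\subsection{The method}

An element of $F$ can be cut into two halves, each a PL-parametrization of a subinterval. Conversely, two parametrizations of adjacent intervals can be joined in exactly one way. In $K\wr F$ there are $|K|$ ways, since the new interior point needs a label. In $V$ two disjoint pieces can be joined in two ways, and in Neretin's group in one. Section~\ref{sec:systems} introduces \emph{subdivision systems}, which describe all these groups, and reduces the three theorems to a statement about such systems (Theorem~\ref{thm:main}).

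To change the number of ways of joining, we keep the pieces and alter the rule by which they are cut. Non-amenability allows one to create a surplus everywhere by changes of bounded size. The difficulty is that each change is expressed in terms of the rules for smaller pieces, and these are altered too, so that the total distortion threatens to be unbounded. In Section~\ref{sec:basic} we arrange all changes in two rounds, each relying only on rules left alone in that round. This requires that there be many ways of joining to begin with. Section~\ref{sec:degree} meets this requirement by performing many cuts at once, and Section~\ref{sec:length} deals with the parameter $r$.

\subsection{Results used without proof}\label{ssec:quoted}

\begin{enumerate}
\item[(Q1)] \emph{The group $F$ is not amenable} \cite{Ope26}; see \cite{KL26} for an exposition. By F{\o}lner's criterion there is therefore, for every constant $C$, a finite set $\Theta\subset F$ such that $|Y\Theta|\ge C|Y|$ for every finite subset $Y$ of a free right $F$-set.
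\item[(Q2)] \emph{A locally finite bipartite graph has a perfect matching if every finite set of vertices on either side has at least as many neighbours as elements.} This is Hall's theorem \cite{Hal48}, combined with the Cantor--Bernstein argument.
\item[(Q3)] \emph{Let a compactly generated locally compact group act on a connected, locally finite graph, and let $v$ be a vertex with compact open stabilizer. Then the orbit map is a coarse equivalence onto the orbit of $v$, equipped with the induced metric. Coarsely equivalent compactly generated groups are quasi-isometric.} See \cite[Chapters 3 and 4]{CH16}.
\end{enumerate}

\section{Subdivision systems}\label{sec:systems}

\subsection{Definitions}

We treat three \emph{types}, called $F$, $T$ and $V$, simultaneously. Fix one of the Cantor sets $\CC_r$. A finite sequence of non-empty, pairwise disjoint clopen sets is \emph{admissible}
\begin{itemize}
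\item in type $F$, if its terms are intervals, each immediately following the previous one;
\item in type $T$, if its terms are arcs of the cyclic order, each immediately following the previous one (the whole set counts as an arc);
\item in type $V$, always.
\end{itemize}
A block of consecutive terms of an admissible sequence is admissible. Admissibility is preserved if such a block is replaced by its union, or if a term is replaced by an admissible sequence having that term as its union.

Let $S$ be a countable set of \emph{letters}. Each letter has a \emph{support}, a non-empty clopen set that is an interval in type $F$ and an arc in type $T$. A \emph{word} is a sequence of at least two letters whose supports form an admissible sequence; its support is their union. In type $V$ we identify two words if they have the same first letter, the same last letter and the same set of letters. The length of a word $w$ is denoted by $|w|$.

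A \emph{subdivision map} $\sigma$ assigns to each letter $x$ a word $\sigma x$ with the same support. We require that the lengths $|\sigma x|$ be bounded and the fibres of $\sigma$ finite. The letters of $\sigma x$ are the \emph{children} of $x$, and $x$ is a \emph{parent} of $\sigma x$.

A \emph{configuration} is a finite set of letters with pairwise disjoint supports. It is \emph{complete} if the supports cover the Cantor set. A word will often be regarded as a configuration. A \emph{$\sigma$-move at $x$} replaces the letter $x$ of a configuration by its children, or does the reverse. Only finitely many moves apply to a given configuration. We write $d(v,w)$ for the least number of moves leading from $v$ to $w$, and $X_k(S)$ for the set of complete configurations with at most $k$ letters, equipped with $d$.

\begin{definition}
The pair $(S,\sigma)$ is a \emph{system} if
\begin{enumerate}
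\item[(S1)] the complete configurations and the moves form a non-empty connected graph;
\item[(S2)] there is $k_0$ such that each $X_k(S)$ lies in a bounded neighbourhood of $X_{k_0}(S)$.
\end{enumerate}
The spaces $X_k(S)$ with $k\ge k_0$ are then quasi-isometric; $X(S)$ denotes any one of them.
\end{definition}

\subsection{Two ways of changing a system}

Two subdivision maps $\sigma$ and $\sigma'$ on the same letters are \emph{equivalent} if there is a constant $R$ such that each $\sigma$-move is a composite of at most $R$ moves for $\sigma'$, and conversely. If one of them defines a system, so does the other, and the two spaces are quasi-isometric.

The second way discards letters. Let $\bar S\subset S$, and suppose there is $q$ such that $\bar S$ meets every sequence $x_1,\dots,x_q$ in which each term is a child of the previous one. Given a word or a configuration $w$, replace letters outside $\bar S$ by their children until none is left, and call the result $\Phi(w)$. For $x\in\bar S$ put $\bar\sigma x=\Phi(\sigma x)$.

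\begin{lemma}\label{lem:discard}
The map $\bar\sigma$ is a subdivision map on $\bar S$. If one of $(S,\sigma)$ and $(\bar S,\bar\sigma)$ is a system, so is the other, and $X(S)$ is quasi-isometric to $X(\bar S)$.
\end{lemma}

\begin{proof}
There is a constant $C$ such that $|\Phi(w)|\le C|w|$ and $d(w,\Phi(w))\le C|w|$ for all $w$, and such that each $\bar\sigma$-move is a composite of at most $C$ moves for $\sigma$. In particular, $\bar\sigma$ has bounded lengths and finite fibres. The map $\Phi$ fixes the configurations of $\bar S$, and it turns a $\sigma$-move into a $\bar\sigma$-move or into no move at all. Hence $\bar d\le d\le C\bar d$ on the configurations of $\bar S$. Moreover $X_k(\bar S)\subset X_k(S)$, and $X_k(S)$ lies within distance $Ck$ of $X_{Ck}(\bar S)$. The assertions follow.
\end{proof}

\subsection{Regular systems}

A \emph{site} is a word in types $F$ and $T$, and the set of letters of a word in type $V$. In type $V$ the parents of a site are the parents of all the words with that set of letters. A subdivision map is \emph{regular of degree $m\ge1$} if every letter has $n$ children and every site of length $n$ has exactly $m$ parents. Condition (S2) is then automatic, since a complete configuration with at least $n$ letters can be shortened by a move.

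\begin{lemma}\label{lem:unique}
Let $S$ and $S'$ be regular systems of the same type and degree, possibly on different Cantor sets. Suppose that both have a complete configuration with $r$ letters. Then $X_k(S)$ is isometric to $X_k(S')$ for every $k$.
\end{lemma}

\begin{proof}
List the two configurations as admissible sequences. Let $S_0$ and $S_0'$ consist of their letters and all descendants of these. Both are ordered forests of $r$ infinite $n$-ary trees; in type $V$ we order the children arbitrarily. Let $\psi\colon S_0\to S_0'$ be the isomorphism of ordered forests. It induces an isomorphism between the Boolean algebras generated by the supports, and this isomorphism preserves admissibility in both directions.

Let $S_{j+1}$ be the set of letters all of whose children lie in $S_j$; thus $S_j\subset S_{j+1}$. Define $S'_{j+1}$ likewise. Suppose that $\psi$ has been extended to a bijection $S_j\to S_j'$ which respects children and is compatible with the isomorphism of Boolean algebras. It then matches the sites of length $n$ in $S_j$ with those in $S_j'$. Corresponding sites have $m$ parents each, and $\psi$ matches the parents that already lie in $S_j$ and $S_j'$. By matching the remaining ones arbitrarily we extend $\psi$ to $S_{j+1}$.

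A move applied to a configuration in $\bigcup_jS_j$ yields another such configuration. By (S1) this union therefore contains all complete configurations, and the same holds for $S'$. So $\psi$ induces an isomorphism of graphs that preserves the number of letters.
\end{proof}

We can now state the result from which Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:C} will be deduced.

\begin{theorem}\label{thm:main}
For given $n$ and given type, the spaces $X(S)$ of all regular systems are quasi-isometric to each other.
\end{theorem}

\subsection{The systems of the groups}\label{ssec:models}

Let $G$ be $F_{n,r}$, $T_{n,r}$ or $V_{n,r}$, according to the type.

\medskip\noindent\emph{The group $G$.} A \emph{chart} is a map $\varphi\colon\CC\to\CC_r$ of the form $\varphi(u_i\xi)=v_i\xi$, where $u_1\CC<\dots<u_s\CC$ is a partition of $\CC$ and $(v_1\CC,\dots,v_s\CC)$ is admissible. Its support is its image, and its children are the charts $\xi\mapsto\varphi(a\xi)$ for $a=0,\dots,n-1$. Every sequence of $n$ charts with admissible supports is the sequence of children of exactly one chart. The charts thus carry a regular subdivision map of degree
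\[
m_0=1\ \text{ in types $F$ and $T$},\qquad m_0=n!\ \text{ in type $V$}.
\]

Call the charts $\xi\mapsto v\xi$ \emph{standard}, and let $o$ be the configuration of the $r$ standard charts onto the sets $\{i\}\times\CC$. Every chart can be split into standard charts by finitely many moves, and every complete configuration of standard charts arises from $o$ by splitting. So (S1) holds. We denote this system by $S(r)$. The group $G$ acts on it by composition. The orbit of $o$ consists of all complete configurations with $r$ letters, and the stabilizer of $o$ is finite.

\medskip\noindent\emph{The group $K\wr G$.} A letter is now a chart $\varphi$ together with a finitely supported function
\[
\big(D\cap\varphi(\CC)\big)\smallsetminus\{\varphi(000\cdots)\}\longrightarrow K .
\]
The children carry the restrictions of this function. In passing to them one forgets its values at the $n-1$ points $\varphi(a00\cdots)$ with $a\ne0$. So the degree is $m_0|K|^{n-1}$. Finitely many splittings remove all non-trivial values, whence (S1) holds. The group $K\wr G$ acts transitively on the complete configurations with $r$ letters, with finite stabilizers.

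\medskip\noindent\emph{The group $\Ner_{n,r}$.} Here the type is $V$. Allow charts with pieces $u_i\xi\mapsto v_i\,w_i(\xi)$, where $w_i\in W$, and take as letters the cosets $\varphi W$. Each coset contains an ordinary chart, so there are countably many letters. The set of children of a letter is well defined, and the isomorphism $W\cong W^n\rtimes\mathrm{Sym}(n)$ shows that it determines the letter. We obtain a regular system of degree $1$; property (S1) is verified as before. The group $\Ner_{n,r}$ acts transitively on the complete configurations with $r$ letters, and the stabilizer of $o$ is the compact open subgroup $W^r\rtimes\mathrm{Sym}(r)$.

\medskip
In each case the number of letters of a complete configuration is congruent to $r$ modulo $n-1$. For $k\ge r$ the space $X_k$ therefore contains the orbit of $o$ and lies within bounded distance of it. By (Q3), \emph{Theorem~\ref{thm:main} implies Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:C}.}

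\section{The basic result}\label{sec:basic}

\begin{proposition}\label{prop:basic}
There is an integer $N$ with the following property. Let $\Lambda$ be a finite set of integers $\ge2$, and let $\sigma$ be a subdivision map whose values have lengths in $\Lambda$. Suppose that every word of length $\ell\in\Lambda$ has exactly $c_\ell$ parents, where $c_\ell\ge N$. Let $c'$ be an integer valued function on these words with $|c'(w)-c_{|w|}|\le1$.

Then $\sigma$ is equivalent to a subdivision map $\sigma'$, again with lengths in $\Lambda$, under which each of these words $w$ has exactly $c'(w)$ parents.
\end{proposition}

The proof occupies sections \ref{ssec:plans} through \ref{ssec:end}. In it, \emph{word} means word with length in $\Lambda$.

\subsection{Fixed, early and late letters}\label{ssec:plans}

Let $F$ act on $\{0,1\}^\N$ in the usual way, and choose $\Theta\subset F$ as in (Q1) for $C=4$. Choose $k\ge2$ so that each element of $\Theta$ is given by a pair of binary trees with exactly $k$ carets, and put $\alpha=2^{-k-4}$. Let $N$ be so large that every integer $c\ge N$ is a sum $f+M$ of positive integers with
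\begin{equation}\label{eq:split}
\alpha f\le M-1\qquad\text{and}\qquad M+1\le2\alpha f .
\end{equation}
Write $c_\ell=f_\ell+M_\ell$ accordingly. Among the parents of each word of length $\ell$, declare $f_\ell$ to be \emph{fixed} and the other $M_\ell$ to be \emph{mobile}.

We shall pass from $\sigma$ to $\sigma'$ by way of an intermediate map $\tau$. All three maps agree on the fixed letters. A \emph{plan} for a clopen set $U$ assigns to each mobile letter $x$ with support $U$ a word $\sigma'x$ with support $U$, and one of the labels \emph{early} or \emph{late}. We put
\[
\tau x=\sigma'x\ \text{ if $x$ is early},\qquad \tau x=\sigma x\ \text{ if $x$ is late}.
\]

Suppose that plans are given for all proper clopen subsets of $U$. A \emph{short path} between two words with support $U$ is a sequence of at most $2k$ moves for $\tau$, made at letters whose supports are properly contained in $U$, at most one of these moves being made at a mobile letter. Two words are \emph{adjacent} if a short path joins them. This relation is reflexive and symmetric.

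We consider three conditions on a plan for $U$.
\begin{enumerate}
\item[(a)] For each mobile letter $x$ with support $U$ there is a short path from $\sigma x$ to $\sigma'x$ that makes no move at a mobile letter with the same label as $x$.
\item[(b)] Each word $w$ with support $U$ has at most $4\alpha f_{|w|}$ mobile $\tau$-parents.
\item[(c)] Each word $w$ with support $U$ has exactly $c'(w)$ parents under $\sigma'$.
\end{enumerate}
The \emph{trivial plan}, in which $\sigma'=\sigma$ and all mobile letters are early, satisfies (a) and (b), whatever the other plans are.

\subsection{An isoperimetric inequality}

For a finite set $E$ of words put $\|E\|=\sum_{w\in E}f_{|w|}$.

\begin{lemma}\label{lem:expand}
Suppose that the plans for the proper clopen subsets of $U$ satisfy {\upshape(b)}. Let $E$ be a finite set of words with support $U$, and let $E^+$ be the set of words adjacent to a word of $E$. Then $E^+$ is finite and $\|E^+\|\ge2\|E\|$.
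\end{lemma}

\begin{proof}
Finiteness follows from (b). Let $\EE$ and $\EE^+$ be the sets of fixed parents of the words in $E$ and in $E^+$. We must show that $|\EE^+|\ge2|\EE|$.

\smallskip\noindent\emph{Step 1: binary trees of descendants.}
Let $x$ be a fixed letter with support $U$. Put $x_\emptyset=x$. For a finite binary string $\beta$, let $x_{\beta0}$ and $x_{\beta1}$ be the first and the last letter of $\tau x_\beta$. The remaining letters of $\tau x_\beta$ form its \emph{inner part}, which may be empty.

Identify a finite binary tree $t$ with the set of addresses of its carets. If $t$ has $j\ge1$ carets, splitting the letters $x_\beta$ with $\beta\in t$ produces a list
\[
e_t(x)=(y_0,\mu_1,y_1,\dots,\mu_j,y_j).
\]
Here the $y_i$ are the letters at the leaves of $t$, from left to right, and $\mu_i$ is the inner part belonging to the caret that separates $y_{i-1}$ from $y_i$.

Let $z$ be such a list, and let $t'$ be any binary tree with $j$ carets. The letters $x'$ with $e_{t'}(x')=z$ are obtained by working upwards in $t'$ and choosing a $\tau$-parent at each caret. At the $i$-th caret one chooses a parent of a word of length $|\mu_i|+2$, and different choices give different letters. Let $P_{t'}(z)$ be the set of letters obtained by choosing fixed parents throughout. Its cardinality
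\[
p(z)=\prod\nolimits_{i=1}^{j}f_{|\mu_i|+2}
\]
does not depend on $t'$. Suppose that $j\le k$ and $x'\in P_{t'}(e_t(x))$. We can pass from $\sigma x$ to $\sigma x'$ by splitting along $t$ and joining along $t'$, without a move at either root. Consequently:
\begin{equation}\label{eq:adjacent}
\text{if $x\in\EE$ and at most one $x_\beta$ with $\beta\in t$ is mobile, then }P_{t'}(e_t(x))\subset\EE^+ .
\end{equation}

\smallskip\noindent\emph{Step 2: letters with a mobile descendant near the root.}
For $1\le|\beta|<k$, let $\EE_\beta$ be the set of those $x\in\EE$ for which $x_\beta$ is mobile while $x_\gamma$ is fixed for every proper prefix $\gamma$ of $\beta$. Let $t$ be the tree whose carets are the prefixes of $\beta$, including $\beta$ itself.

By (b), at most $4\alpha\,p(z)$ letters $x\in\EE_\beta$ satisfy $e_t(x)=z$ for a given list $z$. If there is one, the $p(z)$ letters of $P_t(z)$ lie in $\EE^+$ by \eqref{eq:adjacent}. The sets $P_t(z)$ are pairwise disjoint, and so $|\EE_\beta|\le4\alpha|\EE^+|$. As there are fewer than $2^k$ strings $\beta$,
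\begin{equation}\label{eq:bad}
\sum\nolimits_\beta|\EE_\beta|\le\tfrac14|\EE^+| .
\end{equation}

\smallskip\noindent\emph{Step 3: the remaining letters.}
The set $\EE^*=\EE\smallsetminus\bigcup_\beta\EE_\beta$ consists of those $x\in\EE$ for which all $x_\beta$ with $|\beta|<k$ are fixed.

Say that two infinite sequences of letters have the same \emph{tail} if they become equal after deleting a finite initial segment from each. For a fixed letter $x$ with support $U$, let $\pi(x)$ be the function sending $\xi\in\{0,1\}^\N$ to the tail of the sequence $(x_\beta)$, where $\beta$ runs through the prefixes of $\xi$. This function is injective, because letters at incomparable addresses have disjoint supports. The group $F$ acts freely, by precomposition, on the set $Z$ of injective functions from $\{0,1\}^\N$ to the set of tails.

Let $g\in\Theta$. There are trees $t$ and $t'$ with $k$ carets such that $g$ maps the cones at the leaves of $t'$ onto those at the leaves of $t$, by prefix replacements and in order. Every $x\in\EE^*$ lies in $P_t(e_t(x))$. Choose a bijection $P_t(z)\to P_{t'}(z)$ for each list $z$. By \eqref{eq:adjacent} these bijections combine to an injection $\iota_g\colon\EE^*\to\EE^+$. The letters of $\iota_g x$ at the leaves of $t'$ are those of $x$ at the leaves of $t$, whence
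\[
\pi(\iota_gx)=\pi(x)\circ g .
\]

For $i\ge1$ let $Y_i$ be the set of points of $Z$ that have at least $i$ preimages under $\pi$ in $\EE^*$. The injections $\iota_g$ show that each point of $Y_i\Theta$ has at least $i$ preimages in $\EE^+$. Therefore
\[
|\EE^+|\ge\sum\nolimits_i|Y_i\Theta|\ge4\sum\nolimits_i|Y_i|=4|\EE^*| .
\]
Together with \eqref{eq:bad}, this gives $|\EE|\le\frac12|\EE^+|$.
\end{proof}

\subsection{Construction of a plan}

\begin{lemma}\label{lem:plan}
If the plans for the proper clopen subsets of $U$ satisfy {\upshape(b)}, there is a plan for $U$ that satisfies {\upshape(a)}, {\upshape(b)} and {\upshape(c)}.
\end{lemma}

\begin{proof}
Provide each word $w$ with support $U$ with $c'(w)-f_{|w|}$ \emph{slots}. By \eqref{eq:split}, the number of slots of $w$ and the number of its mobile $\sigma$-parents both lie between $\alpha f_{|w|}$ and $2\alpha f_{|w|}$. Join each mobile letter $x$ with support $U$ to all slots of all words adjacent to $\sigma x$. This defines a locally finite bipartite graph.

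Take a finite set of vertices on one side, and let $E$ be the set of words to which they belong. The set has at most $2\alpha\|E\|$ elements and at least $\alpha\|E^+\|$ neighbours. By Lemma~\ref{lem:expand} and (Q2) there is a perfect matching. Let $\sigma'x$ be the word whose slot is matched with $x$. Then (c) holds.

For each mobile letter $x$ choose a short path from $\sigma x$ to $\sigma'x$. Declare $x$ late if the path makes a move at an early letter, and early otherwise. Since the path makes at most one move at a mobile letter, (a) holds. Finally, a mobile $\tau$-parent of $w$ is either a mobile $\sigma$-parent of $w$ or matched with a slot of $w$. This gives (b).
\end{proof}

\subsection{Conclusion of the proof}\label{ssec:end}

Enumerate the clopen sets as $U_1,U_2,\dots$ and fix $j$. Use the trivial plan for all sets other than $U_1,\dots,U_j$. Then apply Lemma~\ref{lem:plan} to these $j$ sets, in an order in which subsets precede supersets. We obtain subdivision maps $\tau_j$ and $\sigma'_j$ that satisfy (a) and (b) everywhere, and (c) on $U_1,\dots,U_j$.

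The maps $\sigma$ and $\tau_j$ differ only on early letters. If $x$ is early, the path from $\sigma x$ to $\tau_jx$ given by (a) makes its moves at fixed or late letters. It is thus a path for $\sigma$ as well as for $\tau_j$. It runs inside the support of $x$, and so it can be carried out in any surrounding configuration. Hence $\sigma$ and $\tau_j$ are equivalent with constant $2k+1$.

Likewise, $\tau_j$ and $\sigma_j'$ differ only on late letters. If $x$ is late, the path from $\tau_jx$ to $\sigma_j'x$ makes its moves at fixed or early letters, and so it is a path for both maps. It follows that $\sigma$ and $\sigma_j'$ are equivalent with the constant $R=(2k+1)^2$, which does not depend on $j$.

It remains to pass to a limit. All balls in this paragraph are taken with respect to $\sigma$, and they are finite. The word $\sigma_j'x$ lies in the ball of radius $R$ about $\{x\}$. Along a subsequence, $\sigma_j'x$ is therefore eventually constant for every $x$; call its final value $\sigma'x$. The $\sigma_j'$-parents of a word $w$ lie in the ball of radius $R$ about $w$. So $w$ has exactly $c'(w)$ parents under $\sigma'$. A $\sigma_j'$-path of length at most $R$ from $\{x\}$ to $\sigma x$ stays in the ball of radius $R^2$ about $\{x\}$. For large $j$ in the subsequence it is thus a $\sigma'$-path. Hence $\sigma'$ is equivalent to $\sigma$, and Proposition~\ref{prop:basic} is proved.\qed

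\begin{corollary}\label{cor:basic}
The conclusion of Proposition~\ref{prop:basic} holds for every function $c'$ that satisfies $c'(w)\in\{b_{|w|},\,b_{|w|}+1\}$ for some integers $b_\ell\ge N$.
\end{corollary}

\begin{proof}
Finitely many applications of the proposition change the numbers $c_\ell$ into the numbers $b_\ell$, in steps of size at most $1$. One more application produces $c'$.
\end{proof}

\section{Independence of the degree}\label{sec:degree}

\begin{proposition}\label{prop:degree}
Let $S'$ be a regular system of degree $m$ that has a complete configuration with $r$ letters. Then $X(S')$ is quasi-isometric to $X(S(r))$.
\end{proposition}

By Lemma~\ref{lem:unique} it suffices to construct one such system $S'$ for which the conclusion holds. We shall discard letters of $S(r)$ so as to make the numbers of parents large, apply Corollary~\ref{cor:basic}, and then put letters back.

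\subsection{Critical trees}

Put $\ell_j=1+j(n-1)$. A \emph{tree on a site} of length $\ell_j$ is an $n$-ary tree with $j$ carets whose leaves are the letters of the site. In types $F$ and $T$ the tree is ordered and the leaves appear in the given order. In type $V$ it is unordered.

Fix an integer $q\ge2$. Call a tree \emph{small} if it has fewer than $q$ carets. Call it \emph{critical} if it is not small but the $n$ subtrees below its root are. The number of carets of a critical tree lies in
\[
J=\{q,\ q+1,\ \dots,\ n(q-1)+1\}.
\]
For $j\in J$ let $a_j$ be the number of critical trees on a site of length $\ell_j$. Let $\nu_j$ be the number of words that give this site; thus $\nu_j=1$ in types $F$ and $T$, and $\nu_j=\ell_j(\ell_j-1)$ in type $V$.

There are at least $2^{q-2}$ ordered critical trees with $j$ carets, since the first subtree can be any tree with $q-1$ carets. So $a_j\ge2^{q-2}$ in types $F$ and $T$. In type $V$ the number $a_j$ is the ordered count multiplied by $\ell_j!/(n!)^j$, whence $a_j/\nu_j\ge(j-1)!/(n!)^j$. We may therefore choose $q$ so large that
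\begin{equation}\label{eq:large}
a_j\ge N\nu_j\qquad\text{for all }j\in J .
\end{equation}

\subsection{Discarding letters}

There is a function $\lambda\colon S(r)\to\{0,\dots,q-1\}$ that obeys the following rule. If $x$ has the children $x_1,\dots,x_n$ and $s=1+\sum_i\lambda(x_i)$, then
\[
\lambda(x)=s\ \text{ if }s<q,\qquad\lambda(x)=0\ \text{ if }s\ge q .
\]
Indeed, the rule can be imposed on the letters with supports in any given finite family of clopen sets, by putting $\lambda=0$ elsewhere and using induction on inclusion. A pointwise limit of such functions obeys it everywhere.

Put $\bar S=\lambda^{-1}(0)$. Outside $\bar S$ the function $\lambda$ decreases strictly from a letter to its children. So Lemma~\ref{lem:discard} applies, and $X(\bar S)$ is quasi-isometric to $X(S(r))$.

A letter $x\notin\bar S$ is split into letters of $\bar S$ along a small tree with $\lambda(x)$ carets. Hence a letter $x\in\bar S$ is split into $\bar\sigma x$ along a critical tree. Conversely, take a site of $\bar S$ and a critical tree on it, and choose a parent at each caret, working upwards. By the rule, the parents chosen below the root lie outside $\bar S$, and the one chosen at the root lies in $\bar S$.

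It follows that the lengths of the words $\bar\sigma x$ lie in $\Lambda=\{\ell_j\mid j\in J\}$, and that each site of length $\ell_j\in\Lambda$ has $m_0^ja_j$ parents under $\bar\sigma$. In type $V$ they are evenly distributed among the $\nu_j$ words, because in $S(r)$ each ordering of $n$ disjoint charts has exactly one parent. In all types, then, each word of length $\ell_j$ has $m_0^ja_j/\nu_j\ge N$ parents.

\subsection{Putting letters back}

For each site of length $\ell_j\in\Lambda$, distribute the number $m^ja_j$ as evenly as possible among its $\nu_j$ words. By \eqref{eq:large} and Corollary~\ref{cor:basic}, the map $\bar\sigma$ is equivalent to a map $\bar\sigma'$, with lengths in $\Lambda$, under which each such site has $m^ja_j$ parents.

Colour the carets of trees with $m$ colours. For each site with length in $\Lambda$, choose a bijection between its $\bar\sigma'$-parents and the coloured critical trees on it. Each letter of $\bar S$ is thereby given a coloured critical tree.

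Let $S'$ consist of $\bar S$ and of one new letter for every coloured small tree, with at least one caret, on a site of $\bar S$. The support of a new letter is that of its site. We define the children of a letter of $S'$ to be the $n$ subtrees below the root of its tree; a subtree without carets is a letter of $\bar S$. In type $V$ the first and the last child are chosen arbitrarily.

If the letters of a site of length $n$ in $S'$ are joined by a caret of a given colour, the result is a small or a critical coloured tree on a site of $\bar S$. This tree belongs to exactly one letter of $S'$. So $S'$ is regular of degree $m$. Discarding the new letters gives back $\bar S$ with the moves of $\bar\sigma'$. By Lemma~\ref{lem:discard}, $S'$ is a system, and $X(S')$ is quasi-isometric to $X(\bar S)$, hence to $X(S(r))$.

Finally, the number of letters of a complete configuration of $\bar S$ is congruent to $r$ modulo $n-1$. Moves in $S'$ turn it into a configuration with exactly $r$ letters. This completes the proof of Proposition~\ref{prop:degree}.\qed

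\section{Independence of the length}\label{sec:length}

In view of Proposition~\ref{prop:degree}, the next result completes the proof of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:length}
The quasi-isometry type of $X(S(r))$ does not depend on $r$.
\end{proposition}

\begin{proof}
We compare all these spaces with that of a single system $S^*$ on $\CC=\CC_1$. In it, the pieces that contain the point $p=000\cdots$ are cut in two instead of in $n$.

\smallskip\noindent\emph{Step 1: the system $S^*$.}
Call a chart \emph{ordinary} if its support does not contain $p$. The ordinary charts are letters of $S^*$, with their usual children.

List the cones $0^ja\CC$, where $j\ge0$ and $a\ne0$, in decreasing order, and let $y_1,y_2,\dots$ be the standard charts onto them. For $i\ge0$ introduce a \emph{special} letter $z_i$, whose support is the complement of the supports of $y_1,\dots,y_i$, and put $\sigma z_i=(z_{i+1},y_{i+1})$. Next, whenever a site consisting of one special and one ordinary letter has no parent, adjoin a new special letter as its parent, and repeat this step indefinitely. In the end each such site has exactly one parent. Define the \emph{height} of $z_i$ to be $-i$, and that of any other special letter to be one more than the height of its special child.

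A complete configuration contains exactly one special letter. It can be split into some $z_i$ and standard charts, and the result has a common refinement with $\{z_i,y_i,\dots,y_1\}$. So (S1) holds. The special letter can be joined with a neighbour as long as there is another letter, and so (S2) holds as well.

\smallskip\noindent\emph{Step 2: discarding letters.}
Given $r$, let $\bar S$ consist of the ordinary letters and of the special letters whose height is congruent to $1-r$ modulo $n-1$. By Lemma~\ref{lem:discard}, $X(\bar S)$ is quasi-isometric to $X(S^*)$. The configuration $\{z_{r-1},y_{r-1},\dots,y_1\}$ lies in $\bar S$, is complete and has $r$ letters.

Every letter of $\bar S$ has $n$ children, and every site of $n$ ordinary letters has $m_0$ parents. Let $\Sigma$ be the set of sites of length $n$ in $\bar S$ that contain a special letter. A site in $\Sigma$ has one parent for each order in which its ordinary letters can be attached to the special one. The number of its parents thus lies between $1$ and $(n-1)!$.

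\smallskip\noindent\emph{Step 3: correcting the numbers of parents.}
The group $F_{n,1}$ acts freely, by precomposition, on the ordinary charts with a given support. It contains a copy of $F$ (see \cite{BCS01}). We let $F$ act on $\Sigma$ through the ordinary letter whose support has the smallest minimum; this action is free. If $g\in F_{n,1}$ is given by two trees with $s$ carets, then $\varphi$ and $\varphi\circ g$ are joined by at most $2s$ moves at ordinary letters.

Call two sites in $\Sigma$ \emph{close} if they are joined by at most $R$ moves at ordinary letters. By (Q1) we can choose $R$ so that every finite set $E\subset\Sigma$ has at least $n!\,|E|$ sites close to it. Give each site in $\Sigma$ exactly $m_0$ slots. The number of parents and the number of slots of a site both lie between $1$ and $n!$. So (Q2) yields a bijection from the special letters of $\bar S$ onto the slots, which sends each letter $x$ to a slot of a site close to $\bar\sigma x$. Let $\bar\sigma'x$ be a word giving that site, and put $\bar\sigma'=\bar\sigma$ on the ordinary letters.

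The two maps differ only on special letters, and the connecting paths make their moves at ordinary letters. So they are equivalent. The system $(\bar S,\bar\sigma')$ is regular of degree $m_0$ and has a complete configuration with $r$ letters. By Lemma~\ref{lem:unique}, its space is quasi-isometric to $X(S(r))$. Hence $X(S(r))$ is quasi-isometric to $X(S^*)$ for every $r$.
\end{proof}

\begin{remarks}
(i) In type $V$ the non-amenability of $F$ is not needed. The leaves $y_i$ in Lemma~\ref{lem:expand} may then be permuted, and charts may be precomposed with elements of $V_{n,1}$. So both applications of (Q1) can be made with $V$ or $V_{n,1}$, and these groups contain free subgroups of rank $2$. In particular, Theorem~\ref{thm:C} does not depend on \cite{Ope26}.

(ii) Let $Q$ be a subgroup of $\mathrm{Sym}(n)$. In section~\ref{ssec:models} one may replace $W$ by the group of tree automorphisms whose local permutations all lie in $Q$. The result is a regular system of degree $n!/|Q|$. The corresponding locally compact groups of \cite{CDM11} are therefore also quasi-isometric to $V_{n,1}$.
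\end{remarks}

\section*{Notes on related articles}

\emph{Subdivision systems.} For the system $S(r)$, the graph of complete configurations is the $1$-skeleton of the complex of Stein \cite{Ste92} and Farley \cite{Far03}, which goes back to Brown \cite{Bro87}. Changing a subdivision map and discarding letters are Tietze transformations. For diagram groups such transformations are studied by Guba and Sapir \cite{GS06}. Here infinitely many of them are made at once, without equivariance but with uniform bounds.

\emph{Non-amenability.} The use of Hall's theorem to absorb a bounded surplus in a non-amenable space follows Whyte \cite{Why99}. His theorem absorbs a finite direct factor of a group. Proposition~\ref{prop:basic} absorbs a factor at every piece of every subdivision, and it is the division into early and late letters that keeps the distortion bounded.

\emph{Wreath products.} Wreath products of Thompson's groups over the dyadic rationals were shown to be finitely presented by Cornulier \cite{Cor06}. Dyubina \cite{Dyu00} obtains quasi-isometries of wreath products by replacing the lamp group by a bi-Lipschitz equivalent one. Genevois and Tessera \cite{GT24} consider standard wreath products over a non-amenable, one-ended, finitely presented group. They show that finite lamp groups give quasi-isometric wreath products precisely if their orders have the same prime divisors. In Theorem~\ref{thm:A}, by contrast, the lamps disappear altogether.

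\emph{The parameter $r$.} The groups $F_{n,r}$ are isomorphic for all $r$ \cite{Bro87}. Bieri and Strebel prove the corresponding result for every cyclic slope group, by means of a PL-homeomorphism whose breaks accumulate at an end point \cite[section 16.4]{BS16}. The special point of Section~\ref{sec:length} was suggested by their construction.

\emph{Neretin's group.} Le Boudec \cite{LB17} proves that $\Ner_{n,r}$ is compactly presented and that its Dehn function is bounded by that of $V_{n,r}$. By Theorem~\ref{thm:C} the two Dehn functions are equivalent.

\begin{thebibliography}{BCGM12}

\bibitem[BCGM12]{BCGM12} U. Bader, P.-E. Caprace, T. Gelander and S. Mozes, \emph{Simple groups without lattices}, Bull. London Math. Soc. \textbf{44} (2012), 55--67.

\bibitem[BS16]{BS16} R. Bieri and R. Strebel, \emph{On groups of PL-homeomorphisms of the real line}, Math. Surveys Monogr. 215, Amer. Math. Soc., 2016; arXiv:1411.2868.

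\bibitem[Bro87]{Bro87} K. S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra \textbf{44} (1987), 45--75.

\bibitem[BCS01]{BCS01} J. Burillo, S. Cleary and M. Stein, \emph{Metrics and embeddings of generalizations of Thompson's group $F$}, Trans. Amer. Math. Soc. \textbf{353} (2001), 1677--1689.

\bibitem[CDM11]{CDM11} P.-E. Caprace and T. De Medts, \emph{Simple locally compact groups acting on trees and their germs of automorphisms}, Transform. Groups \textbf{16} (2011), 375--411.

\bibitem[Cor06]{Cor06} Y. Cornulier, \emph{Finitely presented wreath products and double coset decompositions}, Geom. Dedicata \textbf{122} (2006), 89--108.

\bibitem[CH16]{CH16} Y. Cornulier and P. de la Harpe, \emph{Metric geometry of locally compact groups}, EMS Tracts in Math. 25, 2016.

\bibitem[Dyu00]{Dyu00} A. Dyubina, \emph{Instability of the virtual solvability and the property of being virtually torsion-free for quasi-isometric groups}, Internat. Math. Res. Notices (2000), no.~21, 1097--1101.

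\bibitem[Far03]{Far03} D. S. Farley, \emph{Finiteness and CAT(0) properties of diagram groups}, Topology \textbf{42} (2003), 1065--1082.

\bibitem[GT24]{GT24} A. Genevois and R. Tessera, \emph{Asymptotic geometry of lamplighters over one-ended groups}, Invent. Math. \textbf{238} (2024), 1--67.

\bibitem[GS06]{GS06} V. S. Guba and M. V. Sapir, \emph{Diagram groups and directed 2-complexes: homotopy and homology}, J. Pure Appl. Algebra \textbf{205} (2006), 1--47.

\bibitem[Hal48]{Hal48} M. Hall, Jr., \emph{Distinct representatives of subsets}, Bull. Amer. Math. Soc. \textbf{54} (1948), 922--926.

\bibitem[KL26]{KL26} S.-h. Kim and Y. Lodha, \emph{A note on the proof of nonamenability of $F$}, preprint, arXiv:2610.18360, 2026.

\bibitem[LB17]{LB17} A. Le Boudec, \emph{Compact presentability of tree almost automorphism groups}, Ann. Inst. Fourier \textbf{67} (2017), 329--365.

\bibitem[Lio08]{Lio08} I. Liousse, \emph{Rotation numbers in Thompson--Stein groups and applications}, Geom. Dedicata \textbf{131} (2008), 49--71.

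\bibitem[Ope26]{Ope26} OpenAI, \emph{Thompson's group $F$ is nonamenable}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Ste92]{Ste92} M. Stein, \emph{Groups of piecewise linear homeomorphisms}, Trans. Amer. Math. Soc. \textbf{332} (1992), 477--514.

\bibitem[Why99]{Why99} K. Whyte, \emph{Amenability, bilipschitz equivalence, and the von Neumann conjecture}, Duke Math. J. \textbf{99} (1999), 93--112.

\end{thebibliography}

\end{document}
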